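\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\mst}{\mathrm{MST}}
\newcommand{\El}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\exc}{\mathrm{exc}}

\title{Euclidean Spanners with Sharp Dependence on the Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every set of $n$ points in $\R^d$ has a $(1+\eps)$-spanner with $2^{O(d)}\eps^{-d+1}n$ edges and lightness $O_d(\eps^{-d}\log\frac1\eps)$. Le and Solomon proved that, for constant $d$, these bounds are tight up to the logarithm, and that the greedy spanner attains both. Their upper and lower bounds are separated by a factor that is at least exponential in $d$. Thus the worst-case number of edges per point is about $(c/\eps)^{d-1}$, with $c$ known only up to a constant factor.

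We obtain two results.
\begin{enumerate}
\item The constant is $c=1/2$. For all $0<\eps\le1$, and up to factors polynomial in $d$:
\begin{itemize}
\item the optimal size is $n\cdot(\frac1{2\eps}\pm O(1))^{d-1}$ in every dimension $d\ge2$;
\item the optimal lightness is $(\frac1{2\eps}\pm O(1))^{d}$ in every dimension $d\ge4$.
\end{itemize}
One spanner attains both upper bounds, with no factor of $\log\frac1\eps$. We also give matching bounds when $n$ is too small for these values to be reached.
\item The greedy spanner does not attain this constant. As $d\to\infty$ and then $\eps\to0$, its constant is $2\Delta_d^{1/d}\pm o(1)$, where $\Delta_d\ge2^{-d}$ is the sphere packing density. Its worst case therefore exceeds the optimal worst case by a factor of at least $(2-o(1))^d$.
\end{enumerate}
\end{abstract}

\section{Introduction}

\paragraph{1.1~ Background and motivation}

\paragraph{Sparse spanners.}
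A \emph{$t$-spanner} for a finite set $P\subset\R^d$ is a graph on $P$, with Euclidean edge weights, in which any two points $x,y$ are joined by a path of length at most $t|xy|$. The parameter $t$ is its \emph{stretch}, and the number of edges per point is its \emph{sparsity}. The subject began with Chew~\cite{Chew86}. The cone-based constructions of \cite{Clarkson87,Keil88,RS91} achieve stretch $1+\eps$ with sparsity $O_d(\eps^{-d+1})$, and so does the greedy spanner \cite{ADDJS93}; see the book \cite{NS07}.

Le and Solomon~\cite{LS19} showed that evenly spaced points on a sphere require sparsity $\Omega_d(\eps^{-d+1})$, for constant $d$ and $\eps=\Omega(n^{-1/(d-1)})$. As recorded in \cite{LSTTZ24}, the hidden factors are $2^{O(d)}$ in the upper bound and $2^{-O(d)}$ in the lower bound. This gap is as large as the effect of multiplying $\eps$ by a constant, and it is polynomial in $n$ once $d=\Theta(\log n)$.

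\begin{question}\label{q:size}
For which constant $c$ is the optimal sparsity about $(c/\eps)^{d-1}$?
\end{question}

Work on high-dimensional spanners \cite{HIS13,AZ23,KP26} mostly seeks bounds in terms of $n$ alone. For example, Andoni and Zhang~\cite{AZ23} show that stretch below $\sqrt2$ can require a nearly quadratic number of edges, even with Steiner points. These results do not determine $c$.

\paragraph{Light spanners.}
The \emph{lightness} of a spanner is its total weight divided by the weight $w(\mst)$ of a minimum spanning tree of $P$. The greedy spanner has lightness bounded in terms of $d$ and $\eps$ \cite{DNS95,NS07}, even in doubling metrics \cite{BLW19}. The bounds of \cite{LS19} are $O_d(\eps^{-d}\log\frac1\eps)$ for the greedy spanner and $\Omega_d(\eps^{-d})$ for any spanner in the worst case. Here too the hidden factors are at least exponentially far apart.

\begin{question}\label{q:light}
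For which constant $c$ is the optimal lightness about $(c/\eps)^{d}$?
\end{question}

\paragraph{Existential optimality.}
Filtser and Solomon~\cite{FS16} proved that, over any graph family closed under edge removal, the worst case of the greedy spanner is as good as the worst case of an optimal spanner. Euclidean point sets do not form such a family. For them, the results of \cite{LS19} give this conclusion up to the factors just discussed.

Two kinds of bad examples for the greedy spanner are known. Le, Solomon, Than, T\'oth and Zhang~\cite{LSTTZ24} found planar sets on which it is far from the optimum \emph{for that set}. Krauthgamer and Petruschka~\cite{KP26} observed that, for large stretch and adversarial tie-breaking, it is too dense on the vertices of a simplex. Neither example addresses the worst case at stretch close to $1$.

\begin{question}\label{q:greedy}
Is the worst case of the greedy $(1+\eps)$-spanner in $\R^d$ optimal up to a factor of $2^{o(d)}$?
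\end{question}

\paragraph{1.2~ Our contribution.}
Unless stated otherwise, hidden constants are absolute; in particular they do not depend on $d$. We begin with a lower bound that has no restriction on $n$ or $d$.

\begin{theorem}\label{thm:lb}
Let $d\ge2$, $n\ge2$, $0<\eps\le1$ and $\sigma=2\eps+\eps^2$. Some set of $n$ points in $\R^d$ forces every $(1+\eps)$-spanner to have $n\cdot\Omega(\min\{n,\sigma^{-d+1}\})$ edges and lightness $\Omega(\min\{n^2,n/\eps,\sigma^{-d}\})$.
\end{theorem}

Note that $1/\sigma\ge\frac1{2\eps}-\frac14$. Our main result is an upper bound with the same leading constant.

\begin{theorem}\label{thm:ub}
There is an absolute constant $C$ such that, for all $d\ge2$ and $0<\eps\le1$, every set of $n$ points in $\R^d$ has a $(1+\eps)$-spanner with
\[
O(d^4\log^2d)\cdot\Big(\frac1{2\eps}+C\Big)^{d-1}\cdot n
\]
edges. If $d\ge4$, the same spanner has lightness $O(d^5\log^2d)\cdot(\frac1{2\eps}+C)^{d}$.
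\end{theorem}

So the answer to Questions~\ref{q:size} and~\ref{q:light} is $c=1/2$. For small $n$, the complete graph has size and lightness at most $n^2$. Also, the union of the $n$ shallow-light trees of \cite{KRY95}, each of root stretch $1+\eps$ and lightness $1+2/\eps$, is a spanner of lightness $O(n/\eps)$. This covers the whole range of $n$.

\begin{corollary}\label{cor:range}
Let $0<\eps\le1$. Up to a factor of $d^{O(1)}e^{O(\eps d)}$, the optimal worst-case size of $(1+\eps)$-spanners for $n$ points in $\R^d$ is $n\cdot\min\{n,(2\eps)^{-d+1}\}$ for $d\ge2$, and the optimal worst-case lightness is $\min\{n^2,n/\eps,(2\eps)^{-d}\}$ for $d\ge4$.
\end{corollary}

\noindent{\bf Remarks.} The remaining gap is polynomial in $d$ whenever $\eps=O(\frac{\log d}d)$. For fixed $\eps$ and $d\to\infty$ we determine the base of the exponential up to an additive constant, but not exactly. For $d\in\{2,3\}$ we do not improve the lightness upper bound of \cite{LS19}. We make no claim about construction time.

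\paragraph{The greedy spanner.}
Let $\Delta_d$ be the largest density of a packing of $\R^d$ by equal balls.

\begin{theorem}\label{thm:greedy}
The greedy $(1+\eps)$-spanner in $\R^d$ always has sparsity at most $2\Delta_d(\frac2\eps+4)^d$. Conversely, for every $\gamma\in(0,1)$ there is $\eps_\gamma>0$ such that, for all $\eps\le\eps_\gamma$ and $d\ge3$, there is a point set in $\R^d$ on which its sparsity and lightness are both at least
\[
\eps^4\,\Delta_d\Big(\frac{2-\gamma}\eps\Big)^d,
\]
however ties are broken.
\end{theorem}

Since $\Delta_d\ge2^{-d}$, this exceeds the bounds of Theorem~\ref{thm:ub} by a factor of $\Omega(\eps^4d^{-6})\cdot(\frac{2-\gamma}{1+2C\eps})^d$. The answer to Question~\ref{q:greedy} is thus negative for every sufficiently small fixed $\eps$.

\paragraph{1.3~ Proof overview and comparison with prior work.}
Theorem~\ref{thm:lb} uses the sphere, as in \cite{LS19}. We choose the points at random and estimate, with no loss in $d$, how much of the sphere lies in an ellipsoid whose foci are on it (Section~\ref{sec:lb}).

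The main new idea is in Section~\ref{sec:sparse}. For a pair $xy$, consider the ball of radius about $2\eps|xy|$ that passes through $y$ and has its center on the segment $xy$. An edge from $x$ to any point of this ball serves the pair. So does an edge from $y$ to any point of the corresponding ball at $x$. We weight the points by solving a concave program, and serve each pair by a random edge into the \emph{heavier} of its two balls. The optimality conditions of the program turn the expected number of edges into the Jacobian of a dilation by $1/(2\eps)$. No packing or covering constant enters this count.

To combine the scales, we start from a greedy spanner of stretch $1+\Theta(\eps/d)$, which may have $d^{\Theta(d)}$ times too many edges. We replace those edges whose two endpoints lie in crowded regions, and show that the other edges are few and light. The weight is controlled by a potential defined on trees (Section~\ref{sec:light}). Paying for long edges by shortening a tree is an idea of \cite{DNS95}, and the gains we draw from branching and from shortcuts parallel those in the cluster arguments of \cite{CW16,BLW19,LS19}. Treating dense and sparse regions separately follows Gottlieb~\cite{Gottlieb15}. The form of these arguments given here loses nothing in $d$.

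For Theorem~\ref{thm:greedy} we place two dense codes on parallel spheres, with two sparse layers of relay points between them (Section~\ref{sec:greedy}). The relays serve all pairs just below a critical length, and no pair just above it. At that length the greedy algorithm has no earlier edge to reuse, so it takes every pair in a whole window of lengths. Wasteful bipartite graphs of this kind also underlie the planar examples of \cite{LSTTZ24}.

\section{Preliminaries}

We write $B(x,r)$ for the closed ball, $\Sph^{d-1}$ for the unit sphere of $\R^d$, and $d_G$ for distance in a graph $G$. A set is \emph{$r$-separated} if its pairwise distances are at least $r$. The \emph{direction} of $xy$ is the unit vector $(y-x)/|xy|$. Put
\[
\El_\eps(x,y)=\{z\in\R^d:\ |xz|+|zy|\le(1+\eps)|xy|\}.
\]
A pair $xy$ of $P$ is \emph{forced} if $\El_\eps(x,y)$ contains no third point of $P$. Every $(1+\eps)$-spanner contains all forced pairs.

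\begin{lemma}\label{lm:ellipse}
Let $0<\lambda<1$ and $p=x+\lambda(y-x)$. Every point $z$ satisfies
\[
(|xz|+|zy|)^2\le|xy|^2+\frac{|zp|^2}{\lambda(1-\lambda)},
\]
with equality if $\lambda=|xz|/(|xz|+|zy|)$.
\end{lemma}
\begin{proof}
We have $|zp|^2=(1-\lambda)|xz|^2+\lambda|zy|^2-\lambda(1-\lambda)|xy|^2$. So the right-hand side equals $|xz|^2/\lambda+|zy|^2/(1-\lambda)$, and the lemma is the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}[Packing]\label{lm:packing}
For $d\ge2$ and $0<\theta\le2$, a $\theta$-separated subset of $\Sph^{d-1}$ has at most $(16/\theta)^{d-1}$ points.
\end{lemma}
\begin{proof}
The balls of radius $\theta/2$ around the points have disjoint interiors and lie in the shell with radii $1\pm\theta/2$. By volume there are at most $2d(1+2/\theta)^{d-1}\le(16/\theta)^{d-1}$ of them.
\end{proof}

The \emph{greedy $t$-spanner} scans the pairs by nondecreasing length, and adds $xy$ if the current distance between $x$ and $y$ exceeds $t|xy|$. It contains the minimum spanning tree that Kruskal's algorithm builds from the same order. The following is standard.

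\begin{fact}\label{fact:greedy}
Let $G$ be the greedy $t$-spanner.
(1) For every edge $e$, every path in $G-e$ between the endpoints of $e$ is longer than $t|e|$.
(2) The directions of the edges at a vertex are $(1-1/t)$-separated.
\end{fact}
\begin{proof}
(1) If $e'$ is the last edge added to a cycle through $e$, then the cycle is longer than $(1+t)|e'|\ge(1+t)|e|$.
(2) Let $xy'$ be added before $xy$, and let $\theta$ be the distance between their directions. Then $t|xy|<|xy'|+t|yy'|$: this is clear if $|yy'|\ge|xy|$, and otherwise $yy'$ was scanned before $xy$. Now substitute $|yy'|\le|xy|-|xy'|+\theta|xy'|$.
\end{proof}

\section{Lower bounds for spanners}\label{sec:lb}

We prove Theorem~\ref{thm:lb}. We may assume $\sigma<1$, since otherwise connectivity suffices.

\begin{claim}\label{clm:cap}
Let $x,y\in\Sph^{d-1}$ with $|xy|\ge1$. A uniformly random $z\in\Sph^{d-1}$ lies in $\El_\eps(x,y)$ with probability at most $18\sigma^{d-1}$.
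\end{claim}
\begin{proof}
Let $z\ne x,y$ be a unit vector in $\El_\eps(x,y)$, and take $\lambda,p$ from the equality case of Lemma~\ref{lm:ellipse}. With $v=1-|p|^2=\lambda(1-\lambda)|xy|^2$ we get $|zp|^2\le\sigma v$. Hence
\[
|z-(1+\sigma)p|^2=(1+\sigma)|zp|^2-\sigma+\sigma(1+\sigma)|p|^2\le\sigma^2 .
\]
So $z$ is within $\sigma$ of a fixed two-dimensional subspace $\Pi$ containing $x$ and $y$. Next, $v/2\le1-|p|\le|zp|\le\sqrt{\sigma v}$ gives $v\le4\sigma$. Thus $|zp|\le2\sigma$ and $\min\{\lambda,1-\lambda\}\le8\sigma$, so $z$ is within $18\sigma$ of $x$ or $y$. This confines the direction of the projection of $z$ on $\Pi$ to a fraction at most $18\sigma$ of the circle.

For random $z$ this direction is uniform and independent of the projection on $\Pi^\perp$. The latter is uniform in the unit ball of $\Pi^\perp$, so its norm is at most $\sigma$ with probability $\sigma^{d-2}$.
\end{proof}

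\paragraph{Proof of Theorem~\ref{thm:lb}.}
Choose $N=\lfloor\sigma^{-d+1}/36\rfloor+2$ independent uniform points on $\Sph^{d-1}$. Call a pair \emph{good} if it is forced and has length at least $1$. By Claim~\ref{clm:cap}, each pair is good with probability at least $1/4$. Fix an outcome $X$ with at least $N^2/8$ ordered good pairs.

By Lemma~\ref{lm:packing}, among any $j\ge2$ points of $X$ there are two within distance $16j^{-1/(d-1)}$. Join them, discard one, and repeat. For $d\ge3$ this gives a spanning tree of weight $O(N^{1-1/(d-1)})=O(N\sigma)$, and hence a tour of length $O(N\sigma)$. For $d=2$ the circular order gives such a tour.

Let $k=\min\{\lfloor n/2\rfloor,N\}$. Pick two independent uniformly random runs of $k$ consecutive points on the tour. The number of good pairs from the first run to the second is at most $k^2$ and has mean at least $k^2/8$. So it is at least $k^2/16$ with probability at least $1/16$. The runs have expected length $O(k\sigma)$. By Markov's inequality, some $Q\subseteq X$ with at most $2k$ points has $\Omega(k^2)$ good pairs and a spanning tree of weight $O(1+k\sigma)$.

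Put $\lfloor n/(2k)\rfloor$ copies of $Q$ on unit spheres whose centers are spaced $10$ apart on a line. Put any remaining points in a tiny cluster $10$ units further along. Good pairs stay forced. Every $(1+\eps)$-spanner therefore has $\Omega(nk)$ edges and lightness $\Omega(\min\{k^2,k/\sigma\})$. The theorem follows, as $k=\Omega(\min\{n,\sigma^{-d+1}\})$ and $2d-2\ge d$. \qed

\section{Sparse spanners}\label{sec:sparse}

In this section and the next, $0<\lambda\le\lambda_0$, where $\lambda_0\le1/100$ is a small absolute constant, and
\[
\eps_0=\lambda/d,\qquad\kappa=\eps_0/100 .
\]

\begin{proposition}\label{prop:main}
For $d\ge4$, every $n$-point set $P\subset\R^d$ has a spanner of stretch $1+\frac\lambda2(1+O(\lambda+\frac1d))$ with $O(d^4\log^2d)\lambda^{-d+1}n$ edges and lightness $O(d^5\log^2d)\lambda^{-d}$.
\end{proposition}

\begin{claim}
Proposition~\ref{prop:main} implies Theorem~\ref{thm:ub}.
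\end{claim}
\begin{proof}
For $d\le3$ the greedy spanner suffices, by Fact~\ref{fact:greedy}(2) and Lemma~\ref{lm:packing}. Let $d\ge4$, and let $C_1$ be the constant hidden in the stretch bound. If $2\eps\le\lambda_0$, take $\lambda=2\eps/(1+C_1(2\eps+\frac1d))$. The stretch is then at most $1+\eps$, and $1/\lambda\le(1+\frac{C_1}d)(\frac1{2\eps}+C_1)$. For larger $\eps$ use the spanner built for $\lambda_0/2$. So $C=C_1+1/\lambda_0$ works.
\end{proof}

Here we give the construction and bound its stretch and size. Its lightness is bounded in Section~\ref{sec:light}.

\subsection{Spanners for pairs of nearly equal length}

\begin{proposition}\label{prop:scale}
Let $\F$ be a set of pairs from a finite set $X\subset\R^d$, with lengths in $[(1-\frac1d)R,R]$. Suppose that any two distinct pairs $xy,xy'\in\F$ satisfy
\begin{equation}\label{eq:hyp}
\kappa R/3\le|yy'|\le2\theta^2R/\kappa,
\end{equation}
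where $\theta$ is the distance between their directions. Then there is a set $E$ of $O(d^3\log d)\lambda^{-d+1}|X|$ edges on $X$, each of length at most $2R$, with the following property. Each pair of $\F$ can be ordered as $(x,y)$ so that some edge $xz\in E$ satisfies
\[
|zy|\le3\lambda R\qquad\text{and}\qquad|xz|+|zy|\le(1+\eps')|xy|,
\]
where $\eps'=\frac\lambda2(1+O(\lambda+\frac1d))$ depends only on $\lambda$ and $d$.
\end{proposition}

\subsubsection{An auxiliary lemma}

For weights $a:X\to[0,\infty)$ and a set $S\subseteq\R^d$, let $a(S)$ be the total weight of $X\cap S$. The next lemma is a case of the optimality condition for maximum likelihood mixtures \cite{Lindsay83}.

\begin{lemma}[Balanced weights]\label{lm:weights}
For every $h>0$ there are weights $a$ such that the function $A(p)=a(B(p,h))$ satisfies
\[
\int_{B(x,h)}\frac{dp}{A(p)}\le1\quad\text{for all }x\in X,\qquad\text{with equality if }a(x)>0 .
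\]
\end{lemma}
\begin{proof}
For nonempty $S\subseteq X$, let $v_S$ be the volume of $\{p:X\cap B(p,h)=S\}$. Maximize $\sum_{S:v_S>0}v_S\log a(S)-a(X)$ over $a\ge0$. This function is upper semicontinuous, is finite at $a\equiv1$, and tends to $-\infty$ as $a(X)\to\infty$. So the maximum is attained, and there $a(S)>0$ whenever $v_S>0$. The partial derivative in $a(x)$ is the displayed integral minus $1$. It is nonpositive at the maximum, and vanishes if $a(x)>0$.
\end{proof}

\subsubsection{Proof of Proposition~\ref{prop:scale}}

Scale so that $R=1$. Let $h=\lambda(1+4\lambda)$ and $h'=\lambda(1+\frac1d+8\lambda)$, and take $a,A$ from Lemma~\ref{lm:weights} with radius $h$. For each ordering $(x,y)$ of a pair of $\F$, let
\[
B_{xy}=B\big(x+\lambda(y-x),\,h'\big).
\]
Every $z\in B_{yx}$ has $|zy|\le\lambda+h'\le3\lambda$. By Lemma~\ref{lm:ellipse}, it also has
\[
|xz|+|zy|\le|xy|+\frac{h'^2}{2\lambda(1-\lambda)|xy|}\le(1+\eps')|xy| .
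\]
So it suffices to \emph{serve} each pair $xy$, by an edge from $x$ into $B_{yx}$ or by an edge from $y$ into $B_{xy}$.

Let $I=[(1-\frac1d)\lambda,\lambda]$. If $q\in B(y,4\lambda)$ and $\mu\in I$, then the point $p=x+\mu(q-x)$ is within $h$ of $x$, and within $\lambda/d+4\lambda^2=h'-h$ of the center of $B_{xy}$. Hence
\begin{equation}\label{eq:contain}
p\in B(x,h)\qquad\text{and}\qquad A(p)\le a(B_{xy}).
\end{equation}
In particular $a(B_{xy})>0$, because $A>0$ almost everywhere on $B(x,h)$. For $x,z\in X$ define
\[
f(x,z)=\max\Big\{\frac{a(z)}{a(B_{xy})}:\ xy\in\F,\ z\in B_{yx}\Big\},
\]
where the maximum of the empty set is $0$. Order each pair of $\F$ so that $a(B_{xy})\le a(B_{yx})$. Then
\begin{equation}\label{eq:cover}
\sum_{z\in X\cap B_{yx}}f(x,z)\ge1 .
\end{equation}

\begin{claim}\label{clm:mass}
For every $x\in X$ we have $\sum_zf(x,z)=O(d^2\lambda^{-d+1})$.
\end{claim}
\begin{proof}
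Let $Q$ be the union of the balls $B(y,4\lambda)$ over $xy\in\F$, and fix $\mu\in I$. Suppose that $f(x,z)>0$ and that $y$ attains the maximum. Then $B(z,h)\subseteq B(y,4\lambda)$, since $h+h'+\lambda\le4\lambda$. The equality case of Lemma~\ref{lm:weights} and \eqref{eq:contain} give
\[
f(x,z)=\int_{B(z,h)}\frac{a(z)}{A(q)}\cdot\frac{dq}{a(B_{xy})}
\le\int_{B(z,h)\cap Q}\frac{a(z)}{A(q)}\cdot\frac{dq}{A(x+\mu(q-x))}.
\]
For each $q$, the weights $a(z)$ with $q\in B(z,h)$ add up to $A(q)$. Summing over $z$ and substituting $p=x+\mu(q-x)$, we obtain
\begin{equation}\label{eq:jacobian}
\sum_zf(x,z)\le\int_Q\frac{dq}{A(x+\mu(q-x))}
=\mu^{-d}\int_{B(x,h)}\mathbf 1\Big[x+\frac{p-x}\mu\in Q\Big]\frac{dp}{A(p)}.
\end{equation}

Next we show that $Q$ is thin as seen from $x$. Suppose that a ray from $x$ meets both $B(y,4\lambda)$ and $B(y',4\lambda)$. As $|xy|,|xy'|\ge1/2$, the directions of $xy$ and $xy'$ are within $16\lambda$ of that of the ray. By \eqref{eq:hyp}, $|yy'|\le2(32\lambda)^2/\kappa=O(d\lambda)$. So each ray from $x$ meets $Q$ in a set of diameter $O(d\lambda)$, at distance at least $1/3$ from $x$.

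For fixed $p$, the indicator in \eqref{eq:jacobian} is therefore $1$ only for a set of $\mu\in I$ of length $O(d\lambda^2)$. This is an $O(d^2\lambda)$ fraction of $I$. Now average \eqref{eq:jacobian} over $\mu\in I$, using $\mu^{-d}\le4\lambda^{-d}$ and $\int_{B(x,h)}dp/A(p)\le1$.
\end{proof}

Let $m=d\ln(4800d)$. For each ordered pair $(x,z)$ independently, put $xz$ in $E$ with probability $\min\{1,mf(x,z)\}$. By Claim~\ref{clm:mass}, the expected number of edges is $O(d^3\log d)\lambda^{-d+1}|X|$.

As in Rogers' covering argument \cite{Rogers57}, we then repair what is left, by adding every unserved pair to $E$. (It serves itself, since $y\in B_{yx}$.) By \eqref{eq:cover}, a pair is unserved with probability at most $e^{-m}$. By \eqref{eq:hyp}, the directions of the pairs at a point are $(\kappa/3)$-separated, so $|\F|\le(4800d/\lambda)^{d-1}|X|$. The repair thus adds at most $\lambda^{-d+1}|X|$ edges in expectation. All edges have length at most $1+3\lambda$. \qed

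\subsection{From a single scale to general point sets}

\subsubsection{Nets, links and thick points}

Let $G$ be the greedy $t_0$-spanner of $P$, where $t_0=1+\eps_0$. For $i\in\mathbb Z$ put $L_i=2^i$ and $r_i=\kappa L_i$. Working from large $i$ downward, choose maximal $r_i$-separated subsets $N_i$ of $P$ with $N_{i+1}\subseteq N_i$. An edge $ab$ of $G$ has \emph{level} $i$ if $L_i\le|ab|<2L_i$. Its \emph{link} is a pair $xy$ of points of $N_i$ with $|ax|,|by|\le r_i$. Links of level $i$ have length in $[0.9L_i,2.1L_i]$. We drop the index $i$ when the level is fixed.

\begin{lemma}\label{lm:links}
Let $xy$ and $xy'$ be the links of two distinct edges of the same level, and let $\theta$ be the distance between their directions. Then $r\le|yy'|\le(\theta/\kappa)^2r$. In particular, the two links are distinct.
\end{lemma}
\begin{proof}
Let the edges be $ab$ and $a'b'$, with $a,a'$ near $x$. We claim that
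\[
t_0|ab|<|a'b'|+t_0(|aa'|+|bb'|).
\]
If $t_0|bb'|\ge|ab|$, this follows from $|a'b'|\ge|ab|/2$. Otherwise the shortest paths from $a$ to $a'$ and from $b'$ to $b$ avoid the edge $ab$, and Fact~\ref{fact:greedy}(1) applies.

Passing to net points gives $|xy|<|xy'|/t_0+|yy'|+8r$. Since $(1-1/t_0)|xy'|\ge80r$, we get $|yy'|-(|xy|-|xy'|)\ge5r$. By symmetry $|yy'|-D\ge5r$, where $D=\big||xy|-|xy'|\big|$. Finally,
\begin{equation}\label{eq:cosine}
|yy'|^2-D^2=|xy||xy'|\theta^2\le5L^2\theta^2,
\end{equation}
so $5r|yy'|\le5L^2\theta^2$.
\end{proof}

\begin{definition}
A point $x\in N_i$ is \emph{$T$-thick} if $|N_i\cap B(x,Tr_i)|\ge320T$. Let $K_i(T)$ be the set of such points. Let $Z_i(T)\supseteq K_i(T)$ be the set of points of $N_i$ that have another point of $N_i$ within distance $Tr_i$.
\end{definition}

The following count is known; see, e.g., \cite{KP26}.

\begin{lemma}\label{lm:count}
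For $T\ge2$ we have $\sum_i|Z_i(T)|=O(n\log T)$.
\end{lemma}
\begin{proof}
Let $j=\lceil\log_2(3T)\rceil$. Each point of $Z_i(T)\cap N_{i+j}$ has a point of $N_i\setminus N_{i+j}$ within distance $Tr_i$, and these points are distinct. So $|Z_i(T)|\le2(|N_i|-|N_{i+j}|)$, and the sum telescopes.
\end{proof}

\subsubsection{The construction}

Let $T_1$ be the least power of two that is at least $32/\kappa$. Let $T_0$ be the least power of two that is at least $\min\{T_1,(64000d)^6\}$; thus $\log T_0=O(\log d)$. The \emph{rank} of $x\in N_i$ is $\infty$ if $x$ is not $T_1$-thick. Otherwise it is the least power of two $T\ge T_0$ for which $x$ is $T$-thick. The rank of a link, and of its edge, is the larger of the ranks of its two endpoints. An edge of $G$ has \emph{Type I} if its rank is $T_0$, \emph{Type III} if its rank is $\infty$, and \emph{Type II} otherwise.

The spanner $H$ keeps all edges of Types II and III, and replaces those of Type I as follows. At each level $i$, split the Type-I links into $O(d)$ groups, so that the lengths in a group lie in $[(1-\frac1d)R,R]$, where $R$ is the largest of them. Lemma~\ref{lm:links} gives \eqref{eq:hyp} for each group. Apply Proposition~\ref{prop:scale} to each group with $X=K_i(T_0)$, and add the resulting edges to $H$.

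\paragraph{Stretch analysis.}
Let $\eps''=(\eps'+\eps_0)/(1-27\lambda)$ and $t=(1+\eps'')t_0$. Then $t=1+\frac\lambda2(1+O(\lambda+\frac1d))$, and $t\le1+3\eps''\le2$ if $\lambda_0$ is small. We show by induction on length that $d_H(a,b)\le(1+\eps'')|ab|$ for every edge $ab$ of $G$. This makes $H$ a $t$-spanner.

Only a Type-I edge needs an argument. By induction, pairs at distance at most $L/2$ have stretch at most $t$ in $H$. Let $xy$ be the link of $ab$, and let $xz$ be the edge given by Proposition~\ref{prop:scale}. Since $|zy|\le9\lambda L\le L/2$,
\begin{align*}
d_H(a,b)\le2tr+|xz|+t|zy|&\le4r+(1+\eps')(|ab|+2r)+27\lambda\eps''L\\
&\le(1+\eps'+8\kappa+27\lambda\eps'')|ab|\le(1+\eps'')|ab|.
\end{align*}

\paragraph{Size analysis.}
The edges of Type II are controlled by the following lemma.

\begin{lemma}\label{lm:typeII}
Let $d\ge4$, $T_0<T\le T_1$ and $x\in N_i$. The number of level-$i$ links $xy$ in which $y$ has rank $T$ is $O(T^{-1/2}\lambda^{-d+1})$.
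\end{lemma}
\begin{proof}
Let $Y$ be the set of these points $y$, and let $Y'\subseteq Y$ be a maximal $(Tr/2)$-separated subset. No point of $Y$ is $(T/2)$-thick, so $|Y|\le160T|Y'|$.

Put $\theta=T\kappa/10\le6.4$. A maximal $(\theta/4)$-separated set shows that $\Sph^{d-1}$ is covered by at most $(64/\theta)^{d-1}$ sets of diameter at most $\theta$. Let $y\ne y'$ be points of $Y'$ whose directions from $x$ lie in the same set, and let $D=\big||xy|-|xy'|\big|$. Lemma~\ref{lm:links} gives $D\le T^2r/100$. By \eqref{eq:cosine}, $D^2\ge T^2r^2/4-T^2r^2/20$, so $D\ge Tr/3$. Each set therefore accounts for at most $1+3T/100\le T$ points of $Y'$. Hence
\[
|Y|\le160\,T^{3-d}\,(64000d/\lambda)^{d-1}.
\]
As $T_0<T_1$, we have $T\ge(64000d)^6$. The lemma follows because $6(d-\frac72)\ge d-1$ for $d\ge4$.
\end{proof}

Charge each Type-II link of rank $T$ to the endpoint opposite an endpoint of rank $T$. The charged point lies in $K_i(T')$ for some $T'\le T$. The number of edges that level $i$ contributes to $H$ through Types I and II is therefore at most
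\begin{equation}\label{eq:level}
O(d^4\log d)\,\lambda^{-d+1}|K_i(T_0)|+O(\lambda^{-d+1})\sum_{2\le T'\le T}T^{-1/2}|K_i(T')|,
\end{equation}
where $T$ and $T'$ both range over powers of two. These edges have length $O(L_i)$. Since $\sum_TT^{-1/2}\log^2T=O(1)$, Lemma~\ref{lm:count} bounds the sum of \eqref{eq:level} over $i$ by $O(d^4\log^2d)\lambda^{-d+1}n$.

A Type-III link has an endpoint $y$ that is not $T_1$-thick. Since $T_1r\ge32L$, the point $y$ belongs to $Z_i(T_1)$ and lies on fewer than $320T_1$ links of its level. So there are $O(nT_1\log T_1)=O(d^2\lambda^{-2}n)$ edges of Type III. This proves the size bound of Proposition~\ref{prop:main}.

\section{Light spanners}\label{sec:light}

We now bound the weight of $H$.

\subsection{A potential function}

View $G$ as a continuous metric space in which each edge is a segment, and distinct edges meet only at common endpoints. Fix a minimum spanning tree $\mst\subseteq G$. Let $G_\rho$ consist of $\mst$ and all edges of $G$ of length at most $\rho$.

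\begin{definition}
A \emph{$\rho$-skeleton} is a finite metric tree $\Gamma$, with a $1$-Lipschitz map $\varphi:\Gamma\to G$ whose image lies in $G_\rho$ and comes within $d_G$-distance $\rho$ of every point of $P$. Let $\Phi(\rho)$ be the infimum of the total length $|\Gamma|$ over all $\rho$-skeletons.
\end{definition}

The function $\Phi$ is nonincreasing and takes values in $[0,w(\mst)]$. Hence, for $c>0$ and $M\ge2$,
\begin{equation}\label{eq:telescope}
\sum_i\big(\Phi(c2^i)-\Phi(Mc2^i)\big)=O(\log M)\,w(\mst).
\end{equation}
We shorten skeletons by two operations.

\paragraph{Pruning at depth $R$.}
Root $\Gamma$. Let $\Gamma'$ be the subtree formed by the root and all points that have a descendant at distance at least $R$, and let $\Lambda=|\Gamma|-|\Gamma'|$. Every point of $\Gamma$ is within $R$ of $\Gamma'$. Below each non-root leaf of $\Gamma'$ a separate path of length $R$ was removed, so there are at most $\Lambda/R$ such leaves. Consequently $\Gamma'$ has at most $\Lambda/R$ \emph{branch points} (points of degree at least $3$), and their degrees sum to at most $3\Lambda/R$.

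\paragraph{Exchange.}
Suppose that the path from $\alpha$ to $\beta$ in a tree begins with an arc of length $s$ that has no branch point. Delete the interior of this arc. Then join $\alpha$ to $\beta$ by a new arc, mapped to a path of length $s'$ from $\varphi(\alpha)$ to $\varphi(\beta)$ in $G$. The result is a tree that is shorter by $s-s'$. Each deleted point was within distance $s$ of $\alpha$, which remains.

\subsection{Thick points and isolated edges}

\begin{lemma}\label{lm:thick}
For $T\ge2$ we have $\sum_ir_i|K_i(T)|=O(\log T)\,w(\mst)$.
\end{lemma}
\begin{proof}
Fix a level with $K=K_i(T)\neq\emptyset$, and put $R=Tr$. By \eqref{eq:telescope}, it suffices to show that $r|K|=O(\Phi(r/8)-\Phi(12R))$.

Let $V$ be a maximal subset of $K$ with pairwise distances greater than $2R$. Let $m$ be the number of points of $N_i$ within distance $2R$ of $V$. Then $m\ge|K|$, and $m\ge320T|V|$ by thickness.

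Let $\Gamma$ be an $(r/8)$-skeleton. For each of the $m$ net points, choose a point of $\Gamma$ mapped within $r/8$ of it. The chosen points are at least $3r/4$ apart in $\Gamma$, so they start disjoint arcs of length $r/4$. The union $W$ of these arcs has length $mr/4$, and $\varphi(W)$ lies within $d_G$-distance $3R$ of $V$.

Prune at depth $R$. Let $U$ be a maximal set of points of $W\cap\Gamma'$ that are at tree distance more than $20R$ from each other and from all branch points of $\Gamma'$. In $\Gamma'$, the $20R$-neighborhood of the branch points has length at most $60\Lambda$, and that of a point of $U$ has length at most $40R$. Therefore
\[
mr/4\le61\Lambda+40R|U|.
\]

Assign each point of $U$ to a point of $V$ within $d_G$-distance $3R$ of its image. In each nonempty class pick one point $\beta$. For every other point $\alpha$ of the class, make an exchange from $\alpha$ to $\beta$ with $s=10R$, using a shortest path of $G$, so that $s'\le6R$. The $10R$-neighborhoods of the points of $U$ are disjoint and unbranched, and an exchange alters only those of its own $\alpha$ and $\beta$. So all the exchanges can be made in turn.

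The new arcs map into $G_{12R}$, and every point of $P$ stays within $r/8+R+10R$ of the image. We have obtained a $12R$-skeleton that is shorter than $\Gamma$ by some $S\ge\Lambda+4R\max\{0,|U|-|V|\}$. Thus $mr/4\le61S+40R|V|\le61S+mr/8$, and $S\ge r|K|/488$.
\end{proof}

\begin{lemma}\label{lm:isolated}
For each $i$, let $F_i$ be a set of level-$i$ edges of $G$ outside $\mst$, in which endpoints of distinct edges are more than $20L_i$ apart. Then $\sum_iL_i|F_i|=O(\eps_0^{-1}\log\eps_0^{-1})\,w(\mst)$.
\end{lemma}
\begin{proof}
Fix a level and put $\rho=\eps_0L/10$. By \eqref{eq:telescope}, it suffices to show that $\Phi(\rho)-\Phi(5L)\ge\rho|F|/2$.

Take a $\rho$-skeleton $\Gamma$ and prune it at depth $L$. For $e=ab\in F$, let $\Omega_e$ be the part of the tree mapped within $d_G$-distance $10L$ of $a$. These sets are disjoint. Discard $e$ if $\Omega_e$ contains a branch point of $\Gamma'$, or contains length at least $\rho$ of $\Gamma\setminus\Gamma'$. At most $2\Lambda/\rho$ edges are discarded.

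Process the remaining edges $e=ab$ in turn. Start at a point of $\Gamma$ mapped within $\rho$ of $a$, and walk toward the root. Since $e$ was not discarded, we reach a point $\alpha\in\Gamma'$ with $d_G(a,\varphi(\alpha))\le2\rho$. Choose $\beta$ for $b$ in the same way.

The image of the current tree avoids the interior of $e$, because $e\notin G_\rho$ and earlier changes were made far from $e$. So do the shortest paths from $a$ to $\varphi(\alpha)$ and from $b$ to $\varphi(\beta)$. By Fact~\ref{fact:greedy}(1), the tree path from $\alpha$ to $\beta$ is longer than $t_0|e|-4\rho\ge|e|+6\rho$. Its initial arc of length $s=|e|+6\rho$ lies in $\Omega_e$, and so has no branch point. Exchange this arc for the path through $e$, for which $s'\le|e|+4\rho$. This saves at least $2\rho$, and changes the tree only inside $\Omega_e$.

In the end every point of $P$ is within $\rho+L+(2L+6\rho)\le5L$ of the image, so we have a $5L$-skeleton. The total saving is at least $\Lambda+2\rho\max\{0,|F|-2\Lambda/\rho\}\ge\rho|F|/2$.
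\end{proof}

\subsection{Completing the proof of Proposition~\ref{prop:main}}

The edges counted in \eqref{eq:level} have length $O(r_i/\kappa)$. Multiply \eqref{eq:level} by this length, sum over $i$, and apply Lemma~\ref{lm:thick}. Their total weight is $O(d^5\log^2d)\lambda^{-d}\,w(\mst)$.

It remains to treat the Type-III edges outside $\mst$. For each such edge, mark an endpoint of its link that is not $T_1$-thick. Let $F_i$ be a maximal set of these edges of level $i$ whose marked points are more than $25L_i$ apart. It satisfies the hypothesis of Lemma~\ref{lm:isolated}.

The link of each level-$i$ edge under consideration lies in $B(y,32L_i)$ for the marked point $y$ of some edge of $F_i$. This ball has fewer than $320T_1$ points of $N_i$. So there are $O(T_1^2|F_i|)$ such edges. By Lemma~\ref{lm:isolated}, their weight over all levels is
\[
O\big(T_1^2\,\eps_0^{-1}\log\eps_0^{-1}\big)\,w(\mst)=O(d^4\lambda^{-4})\,w(\mst).
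\]
As $d\ge4$, this proves Proposition~\ref{prop:main}, and with it Theorem~\ref{thm:ub}. \qed

\section{The greedy spanner in high dimensions}\label{sec:greedy}

In this section we prove Theorem~\ref{thm:greedy}. Now $G$ denotes the greedy $(1+\eps)$-spanner, and $\omega_d$ is the volume of the unit ball of $\R^d$.

\subsection{The upper bound}

By Fact~\ref{fact:greedy}(2), the set $Y$ of edge directions at a vertex is $\xi$-separated, where $\xi=\eps/(1+\eps)$. Place a translate of $Y$ around each point of a Poisson process of intensity $1/(\omega_d(1+\xi)^d)$. Delete every point that is within $1+\xi$ of a center other than its own. Each point survives with probability $1/e$, and the survivors are $\xi$-separated. The balls of radius $\xi/2$ around them form a packing, so
\[
|Y|\le e\,\Delta_d\Big(\frac{2(1+\xi)}\xi\Big)^d=e\,\Delta_d\Big(\frac2\eps+4\Big)^d .
\]
The sparsity is at most half the maximum degree, which gives the upper bound.

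\subsection{The lower bound}

Fix $0<\gamma\le1/10$. It suffices to prove the bound with $2-4\gamma$ in place of $2-\gamma$. From here on, hidden constants may depend on $\gamma$, and $o(1)$ refers to $\eps\to0$. Neither depends on $d$.

\paragraph{Four spheres.}
Put $s=2\sin\frac\gamma2$, $\eta=s\tan\gamma$, $\ell_0=s/\cos\gamma$, $\nu=(1-\cos\frac\gamma2)/100$ and $\varrho=\sqrt{1-\nu(1-\nu)s^2}$. In $\R^{d-1}\times\R$ consider the horizontal spheres
\[
\Sigma_0=\Sph^{d-2}\times\{0\},\quad\Sigma_1=\varrho\,\Sph^{d-2}\times\{\nu\eta\},\quad
\Sigma_2=\varrho\,\Sph^{d-2}\times\{(1-\nu)\eta\},\quad\Sigma_3=\Sph^{d-2}\times\{\eta\}.
\]
The \emph{angle} of two points is the angle between their horizontal components. A segment from $\Sigma_0$ to $\Sigma_3$ of angle $\gamma$ has length $\ell_0$, has inclination $\gamma$ to the horizontal, and meets both $\Sigma_1$ and $\Sigma_2$.

For $x\in\Sigma_0$ and $y\in\Sigma_3$ of angle $\theta$, write $\ell(\theta)=|xy|$ and $\exc(h)=|xh|+|hy|-|xy|$. Let
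\[
g(\theta)=\min_{h_1\in\Sigma_1,\ h_2\in\Sigma_2}\big(|xh_1|+|h_1h_2|+|h_2y|-|xy|\big).
\]

\begin{lemma}\label{lm:smooth}
The function $g$ does not depend on $d$. It is smooth near $\gamma$, and $g(\gamma)=g'(\gamma)=0<g''(\gamma)$.
\end{lemma}
\begin{proof}
The distance between points of two given spheres increases with their angle. By the spherical triangle inequality, the minimum is attained with all horizontal components in one plane. So we may take $d=3$.

Fix $x$. The expression $\Psi$ being minimized is a smooth nonnegative function of the polar angles of $y,h_1,h_2$. It vanishes at the straight configuration with $\theta=\gamma$. Let $\theta$ be near $\gamma$, and let $c_j$ be the point of $xy$ at the height of $\Sigma_j$. A point $h$ at distance $w$ from the line $xy$ has $|xh|+|hy|\ge\sqrt{|xy|^2+4w^2}$. Hence $|h_jc_j|=O(\sqrt\Psi)$.

The horizontal component of $c_j$ has squared norm $1-2\nu(1-\nu)(1-\cos\theta)$. At $\theta=\gamma$ this equals $\varrho^2$ and has nonzero derivative. So $|\theta-\gamma|=O(\sqrt\Psi)$, and then $h_1,h_2$ are also within $O(\sqrt\Psi)$ of their straight positions. Thus $\Psi$ grows quadratically away from its zero, and its Hessian there is positive definite. By the implicit function theorem, the minimizers $h_1,h_2$ depend smoothly on $\theta$. So $g$ is smooth, and $g(\theta)=\Theta((\theta-\gamma)^2)$.
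\end{proof}

It follows that $g-\eps\ell$ has a zero $\theta^*=\gamma+\Theta(\sqrt\eps)$. On the interval $|\theta-\theta^*|\le\eps^{3/4}$, the derivative of $g-\eps\ell$ is positive of order $\sqrt\eps$, and $g=(1+o(1))\eps\ell_0$. Put $\tau=\eps^{5/4}$. Then
\begin{equation}\label{eq:threshold}
g\le\eps\ell-\Omega(\eps^{7/4})\ \text{ on }[\theta^*-\eps^{3/4},\theta^*-\tau],\qquad g>\eps\ell\ \text{ on }(\theta^*,\theta^*+\tau].
\end{equation}

\paragraph{The point set.}
Let $\delta=(1+\gamma)\eps\ell_0$. By averaging, a unit ball of $\R^{d-2}$ contains a $\delta$-separated set of at least $\Delta_{d-2}(2/\delta)^{d-2}$ points. Lift it to a hemisphere of $\Sigma_0$, which does not decrease distances, and call the result $P_0$. Let $P_3\subset\Sigma_3$ be a rotated copy of $P_0$; we choose the rotation later. For $j=1,2$, let $P_j$ be a maximal $(\eps/\nu)$-separated subset of $\Sigma_j$. By Lemma~\ref{lm:packing}, $|P_j|\le\delta^{-d+2}\le|P_0|$. Our point set is $P=P_0\cup P_1\cup P_2\cup P_3$.

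Call $(x,y)\in P_0\times P_3$ \emph{critical} if its angle is within $\eps^{3/4}$ of $\theta^*$. Every point of $\El_{2\eps}(x,y)$ is then within $O(\sqrt\eps)$ of the point of the line $xy$ at the same height. If a segment $ab$ has inclination at least $\gamma/2$, and $a'$ has the same height as $a$, then projecting on $ab$ gives
\begin{equation}\label{eq:side}
|aa'|+|a'b|-|ab|\ge100\nu\,|aa'|.
\end{equation}
In particular, the points of $\El_{2\eps}(x,y)$ on $\Sigma_0$ and on $\Sigma_3$ are within $O(\eps)$ of $x$ and of $y$, respectively.

\begin{claim}\label{clm:forced}
Let $(x,y)$ be critical. Any two points $a\in P_j$, $b\in P_{j+1}$ in $\El_{2\eps}(x,y)$ form a forced pair.
\end{claim}
\begin{proof}
The segment $ab$ has inclination $\gamma+o(1)$, and $\El_\eps(a,b)$ meets neither of the other two spheres. For any further point of $P_j\cup P_{j+1}$ we use \eqref{eq:side}. A detour through $P_1$ or $P_2$ costs at least $100\eps>\eps|ab|$. A detour through $P_0$ or $P_3$ costs at least $100\nu\delta>\eps|ab|$, since in that case $|ab|\le2\nu\ell_0$.
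\end{proof}

\begin{claim}\label{clm:early}
A critical pair of angle at most $\theta^*-\tau$ is not an edge of $G$.
\end{claim}
\begin{proof}
Move the minimizers $h_1,h_2$ in the definition of $g$ to nearest points of $P_1,P_2$. Along great circles, the path length has zero first derivative at the minimizers, and has second derivative $O(1)$. So it grows by $O(\eps^2)$. By \eqref{eq:threshold}, the new path has length at most $(1+\eps)|xy|$. Its edges are in $G$ by Claim~\ref{clm:forced}, and Fact~\ref{fact:greedy}(1) applies.
\end{proof}

\begin{claim}\label{clm:skip}
Let $(x,y)$ be critical. No edge of $G$ with both endpoints in $\El_\eps(x,y)$ joins $P_1$ to $P_3$, or $P_0$ to $P_2$.
\end{claim}
\begin{proof}
For $h_1\in\Sigma_1$ and $h_2\in\Sigma_2$ in $\El_{2\eps}(x,y)$, put $Z=|h_1h_2|+|xy|-|h_1y|-|xh_2|$. Then
\begin{align}
|xh_1|+|h_1h_2|+|h_2y|-|xy|&=\exc(h_1)+\exc(h_2)+Z,\label{eq:two}\\
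|h_1h_2|+|h_2y|-|h_1y|&=\exc(h_2)+Z.\label{eq:one}
\end{align}
The squared distance from $h_1$ to the line $xy$ is at most $2|xh_1|\exc(h_1)\le5\nu\eps\ell_0^2$, and the same bound holds for $h_2$. The four segments in $Z$ have length at least $\ell_0/2$, and their projections on the line $xy$ cancel. Hence $|Z|\le40\nu\eps\ell_0\le0.01\eps\ell_0$.

By symmetry, $\exc$ has the same minimum on $\Sigma_1$ as on $\Sigma_2$. The minimizers in the definition of $g$ lie in $\El_{2\eps}(x,y)$. Applying \eqref{eq:two} to them shows that this common minimum is at most $0.51\eps\ell_0$. Rounding as in Claim~\ref{clm:early}, we find $h_2\in P_2$ with $\exc(h_2)\le0.52\eps\ell_0$.

Now let $h_1\in P_1$ and $y'\in P_3$ lie in $\El_\eps(x,y)$. The function $u\mapsto|h_2u|-|h_1u|$ has gradient $o(1)$ on the segment $yy'$, whose length is $O(\eps)$. So \eqref{eq:one} gives
\[
|h_1h_2|+|h_2y'|-|h_1y'|\le0.6\eps\ell_0<\eps|h_1y'| .
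\]
The pairs $h_1h_2$ and $h_2y'$ are forced, so $h_1y'\notin G$ by Fact~\ref{fact:greedy}(1). The other case is symmetric.
\end{proof}

\begin{lemma}\label{lm:window}
Every pair $(x,y)\in P_0\times P_3$ whose angle lies in $(\theta^*,\theta^*+\tau]$ is an edge of $G$.
\end{lemma}
\begin{proof}
Let $\pi$ be a shortest path from $x$ to $y$ in $G$. Its length is at most $(1+\eps)|xy|$, so it lies in $\El_\eps(x,y)$. By \eqref{eq:threshold}, it cannot visit $P_1$ and later $P_2$. It cannot visit them in the opposite order either, since its length would exceed $2|xy|$. So $\pi$ misses $P_1$ or $P_2$. By Claim~\ref{clm:skip}, it traverses an edge from some $x'\in P_0$ to some $y'\in P_3$.

As $|xx'|,|yy'|=O(\eps)$, the pair $(x',y')$ is critical. By Claim~\ref{clm:early} its angle exceeds $\theta^*-\tau$, so $|x'y'|\ge|xy|-O(\tau)$. If $(x',y')\ne(x,y)$, then $\pi$ has length at least $|xy|+\delta-O(\tau)>(1+\eps)|xy|$, a contradiction.
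\end{proof}

\paragraph{Completing the proof of Theorem~\ref{thm:greedy}.}
Rotate $P_3$ uniformly at random. The angle of a given pair of $P_0\times P_3$ then has density at least $\frac1\pi\sin^{d-3}\theta$. So, for some rotation, Lemma~\ref{lm:window} yields at least $|P_0|^2\,\frac\tau\pi\sin^{d-2}\gamma$ edges. We have $|P|\le4|P_0|$ and
\[
\frac{\sin\gamma}\delta=\frac{\cos\frac\gamma2\,\cos\gamma}{(1+\gamma)\eps}\ge\frac{1-2\gamma}\eps .
\]
The number of these edges per point is therefore $\Omega(\tau)\,\Delta_{d-2}\,((2-4\gamma)/\eps)^{d-2}$.

Finally, $\Delta_{k-1}=\Omega(\Delta_k)$ for all $k\ge2$. Indeed, the points of a $1$-separated subset of $\R^k$ that lie in a slab of width $k^{-1/2}$ project to a $\sqrt{1-1/k}$-separated subset of $\R^{k-1}$. Averaging over slabs gives the claim, since $\omega_{k-1}/\omega_k=\Theta(\sqrt k)$.

So $G$ has sparsity $\Omega(\eps^{13/4})\,\Delta_d\,((2-4\gamma)/\eps)^d$. The edges we counted have length at least $\ell_0$, and $w(\mst)\le3|P|$, so the same bound holds for the lightness. For small $\eps$ the factor $\Omega(\eps^{13/4})$ exceeds $\eps^4$. \qed

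\end{document}
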